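# Interpolating and sampling sequences for Paley–Wiener spaces and Muckenhoupt's $(A_p)$ condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the interpolating sequences and the sampling sequences for the Paley–Wiener spaces $L^p_\pi$ ($1<p<\infty$) by means of Muckenhoupt's $(A_p)$ condition, with no restriction on the location of the points. We also prove that every interpolating sequence is contained in a complete interpolating sequence. The proofs rest on two applications of Brouwer's fixed point theorem. The first describes the Toeplitz operators that are bounded below on $H^p$. The second shows that every inner function is a uniform limit of interpolating Blaschke products multiplied by invertible elements of $H^\infty$.

## 1. Introduction

This paper deals with interpolation and sampling in the spaces $L^p_\pi$ ($1<p<\infty$) of entire functions of exponential type at most $\pi$ that belong to $L^p(\mathbb R)$. For a sequence $\Lambda=\{\lambda_k\}$ of complex numbers, $\lambda_k=\xi_k+i\eta_k$, and data $a=\{a_k\}$, put
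$$
\|a\|_\Lambda^p=\sum_k|a_k|^pe^{-p\pi|\eta_k|}(1+|\eta_k|), \tag{1}
$$
and write $\|f\|_\Lambda$ when $a_k=f(\lambda_k)$. We call $\Lambda$ *interpolating* for $L^p_\pi$ if the problem
$$
f(\lambda_k)=a_k \tag{2}
$$
has a solution $f\in L^p_\pi$ whenever $\|a\|_\Lambda<\infty$. We call it *sampling* if $\|f\|_\Lambda\asymp\|f\|_p$ for $f\in L^p_\pi$. A *complete interpolating sequence* is one with both properties; equivalently, (2) is always uniquely solvable.

Lyubarskii and Seip [10] characterized the complete interpolating sequences, extending the results of Pavlov [15], Nikol'skii [13] and Minkin [11] for $p=2$. The sequence must satisfy Carleson's condition, its generating function $S$ must have exponential type $\pi$, and $(|S(x)|/\operatorname{dist}(x,\Lambda))^p$ must be an $(A_p)$ weight.

As far as we know, the two properties have been characterized separately only for $p=2$. Khrushchev, Nikol'skii and Pavlov [8] treated interpolating sequences in a half-plane by means of Nehari's theorem. Ortega-Cerdà and Seip [14] treated real sampling sequences by means of de Branges' theory. For other $p$ there are density conditions and results with a loss in the exponential type (see [5]), which leave the critical case undecided.

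We shall characterize each of the two properties for all $1<p<\infty$ and all complex sequences. We shall also prove that *every interpolating sequence is part of a complete interpolating sequence*. This appears to be new even for $p=2$. Seip [19] showed that such a completion is in general impossible with real points, and Belov [2] showed that an incomplete system of exponentials can always be enlarged to a complete and minimal one. The range of $p$ is the natural one, since for $p\le 1$ and $p=\infty$ complete interpolating sequences do not exist [10].

Following [8], we translate both problems into questions about a Toeplitz operator. Two new results are then needed. Theorem 3 says that a unimodular symbol which gives an operator bounded below on $H^p$ is the product of an inner function and the symbol of an invertible operator. Theorem 4 allows us to replace this inner function by an interpolating Blaschke product. It answers Problem 1.2 of Nicolau and Suárez [12].

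As an application, we show that every model space has a Riesz basis of reproducing kernels.

## 2. Preliminary observations and statement of the main results

Throughout, $1/p+1/q=1$. We write $H^p_\pm$ for the Hardy spaces of the half-planes $\mathbb C^\pm$, $P_\pm$ for the Riesz projections, and $h^\#(z)=\overline{h(\bar z)}$. Outer functions may carry a unimodular constant factor. We use freely the classical theory of Carleson measures and of interpolation in Hardy spaces [4]. We also use that for $f\in L^p_\pi$ the function $e^{\pm i\pi z}f$ lies in $H^p$ of every half-plane $\pm\Im z>a$, and that the $L^p$ norms over horizontal lines are equivalent norms on $L^p_\pi$ [9].

A weight $w>0$ satisfies the $(A_p)$ condition if
$$
\sup_J\Big(\frac1{|J|}\int_Jw\Big)\Big(\frac1{|J|}\int_Jw^{-1/(p-1)}\Big)^{p-1}<\infty,
$$
where $J$ runs over all intervals, or all arcs in the case of the circle $\mathbb T$. On the line this implies $\int w(x)(1+|x|)^{-p}dx<\infty$ [7].

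Let $Q(x,r)$ be the square with center $x\in\mathbb R$, side $2r$, and sides parallel to the axes. We call $\Lambda$ a *Carleson sequence* if
$$
\sum_{\lambda_k\in Q(x,r)}(1+|\eta_k|)\le Cr,\qquad x\in\mathbb R,\ r\ge1, \tag{3}
$$
$$
|\lambda_j-\lambda_k|\ge c\,(1+|\eta_j|),\qquad j\ne k. \tag{4}
$$
This is equivalent to condition (i) of [10, Theorem 1]. Every interpolating sequence for $L^p_\pi$ is a Carleson sequence. Indeed, its part in $\Im z\ge-1$ is $H^p$-interpolating in $\Im z>-2$, and its part in $\Im z\le1$ is $H^p$-interpolating in $\Im z<2$. For sampling, the following standard lemma reduces matters to Carleson sequences.

**Lemma 1.** *A sequence is sampling if and only if it satisfies (3) and has a sampling subsequence that satisfies (4).*

*Proof.* By Carleson's embedding theorem, (3) implies $\|f\|_\Lambda\le C\|f\|_p$. The converse follows by testing on $\sin\pi(z-w)/(z-w)$ with $w=x\pm ir$. It remains to thin out a sampling sequence.

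For $0<\varepsilon<1/4$, let $\Lambda_\varepsilon$ be a maximal subsequence whose points satisfy $|\lambda_j-\lambda_k|\ge\varepsilon(1+\min(|\eta_j|,|\eta_k|))$. Each $\lambda_k$ is within $\varepsilon(1+|\eta_k|)$ of some $\mu_k\in\Lambda_\varepsilon$. By (3), the number of indices sharing the same $\mu_k$ is bounded independently of $\varepsilon$. Put $g=e^{\pm i\pi z}f$, with the sign of $\eta_k$, and let $z_k$ maximize $|g|$ on the disk $|z-\lambda_k|\le(1+|\eta_k|)/2$. Cauchy's estimate gives $|g(\lambda_k)|\le|g(\mu_k)|+C\varepsilon|g(z_k)|$. Since $\{z_k\}$ again satisfies (3),
$$
\|f\|_p\le C\|f\|_\Lambda\le C\|f\|_{\Lambda_\varepsilon}+C\varepsilon\|f\|_p .
$$
It suffices to take $\varepsilon$ small. ∎

Next we move the points away from the real line. Define
$$
\rho_\Lambda(z)=\min\Big(1,\frac{\operatorname{dist}(z,\Lambda)}{1+|\Im z|}\Big).
$$

**Lemma 2.** *Let $\Lambda_0$ lie in a horizontal strip, and let $\Lambda_0'=\Lambda_0+ib$ with $b$ real. Suppose that $\Lambda_0$, $\Lambda_0'$, $\Lambda_1$ are disjoint and that their union is a Carleson sequence. Put $\Lambda=\Lambda_0\cup\Lambda_1$ and $\Lambda'=\Lambda_0'\cup\Lambda_1$. Then there is a meromorphic function $m$ with $|m|\asymp\rho_{\Lambda'}/\rho_\Lambda$ in $\mathbb C$. Moreover, $\Lambda$ is interpolating (sampling) if and only if $\Lambda'$ is.*

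*Proof.* We use a product of the kind appearing in [10, Lemma 3]:
$$
m(z)=\prod_{\lambda\in\Lambda_0}e^{i\theta_\lambda}\Big(1-\frac{ib}{z-\lambda}\Big),
$$
where $\theta_\lambda=-b\,\Re(1/\lambda)$ for $|\lambda|>1$ and $\theta_\lambda=0$ otherwise. For fixed $z$ the factors are $1+O(|\lambda|^{-2})$, so the product converges. Their squared moduli are $1+O((1+|\Im z|)/|z-\lambda|^2)$, and the sum of these error terms over $|z-\lambda|\ge1$ is bounded uniformly in $z$. Hence $|m|\asymp\rho_{\Lambda_0'}/\rho_{\Lambda_0}\asymp\rho_{\Lambda'}/\rho_\Lambda$.

Given data $a$ on $\Lambda$, set
$$
R_a(z)=\sum_{\lambda\in\Lambda_0}a_\lambda\,(\operatorname{Res}_\lambda m)\,\frac{\sin\pi(z-\lambda)}{\pi(z-\lambda)^2}.
$$
At distance at least $c$ from $\Lambda_0$, Hölder's inequality gives
$$
|R_a(z)|^pe^{-p\pi|\Im z|}\le C\sum_{\lambda\in\Lambda_0}\frac{|a_\lambda|^p}{|z-\lambda|^2}.
$$
By (3) and (4), $\sum_{\mu\in\Lambda'}(1+|\Im\mu|)|\mu-\lambda|^{-2}\le C$ for $\lambda\in\Lambda_0$. So, if $\ell$ is a horizontal line far from $\Lambda_0\cup\Lambda_0'$,
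$$
\|R_a\|_{L^p(\ell)}+\|R_a\|_{\Lambda'}\le C\|a\|_\Lambda .
$$
Consequently, the formula $g=mf-R_a$ gives a one-to-one correspondence between the solutions $f\in L^p_\pi$ of (2) and the functions $g\in L^p_\pi$ with
$$
g=-R_a\ \text{ on }\Lambda_0',\qquad g=ma-R_a\ \text{ on }\Lambda_1 .
$$
The latter data have norm at most $C\|a\|_\Lambda$, and $\|f\|_p\le C\|g\|_p+C\|a\|_\Lambda$. Thus each of the two properties passes from $\Lambda'$ to $\Lambda$. The converse follows by symmetry. ∎

Given a Carleson sequence $\Lambda$, choose $\delta>0$ so that its points are at least $10\delta$ apart. Apply Lemma 2 with $\Lambda_0=\Lambda\cap\{|\Im z|<\delta\}$ and $b=2\delta$. From now on $\Lambda'$ denotes the resulting sequence, which avoids the strip $|\Im z|<\delta$.

For a Carleson sequence $\Lambda$ avoiding such a strip, let $B_\pm$ be the Blaschke product in $\mathbb C^\pm$ with zeros $\Lambda\cap\mathbb C^\pm$. Then $|B_\pm|\asymp\rho_\Lambda$ in $\mathbb C^\pm$. Put
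$$
\phi_\Lambda(x)=e^{-2\pi ix}B_+(x)\overline{B_-(x)},\qquad x\in\mathbb R.
$$
By (3), this function has a bounded derivative. Let $T_\phi f=P_+(\phi f)$ be the Toeplitz operator with symbol $\phi$ on $H^p_+$. The next lemma is a two-sided version of the reduction in [8]; compare [11].

**Lemma 3.** *Let $\Lambda$ be a Carleson sequence avoiding a strip $|\Im z|<\delta$, and let $\phi=\phi_\Lambda$. Then $\Lambda$ is interpolating if and only if $T_\phi$ is onto, and sampling if and only if $T_\phi$ is bounded below.*

*Proof.* Consider the subspaces $X_\pm=e^{\mp i\pi z}H^p_\pm$ and $Y_\pm=B_\pm X_\pm$ of $L^p(\mathbb R)$. We have $X_\pm\supset H^p_\pm$ and $X_+\cap X_-=L^p_\pi$. By the Shapiro–Shields theorem, restriction identifies $X_\pm/Y_\pm$ with the space of data on $\Lambda\cap\mathbb C^\pm$ of finite norm (1). Division by the unimodular function $e^{i\pi x}B_-$ carries $Y_+$ to $\phi H^p_+$ and $Y_-$ to $H^p_-$.

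Thus $\Lambda$ is interpolating if and only if $x_++Y_+$ meets $x_-+Y_-$ for all $x_\pm\in X_\pm$. This means that $Y_++Y_-=L^p$, that is, $T_\phi$ is onto.

Similarly, $\Lambda$ is sampling if and only if
$$
\|f\|_p\le C\operatorname{dist}(f,Y_+)+C\operatorname{dist}(f,Y_-),\qquad f\in X_+\cap X_-, \tag{5}
$$
while $T_\phi$ is bounded below if and only if
$$
\|y_+\|_p\le C\|y_+-y_-\|_p,\qquad y_\pm\in Y_\pm . \tag{6}
$$
The triangle inequality shows that (6) implies (5). For the converse, put $u=y_+-y_-$ and apply (5) to $f=y_+-P_+u=y_-+P_-u$. ∎

Our main results are the following.

**Theorem 1.** *Let $1<p<\infty$. For a sequence $\Lambda\subset\mathbb C$ the following are equivalent.*

(i) *$\Lambda$ is interpolating for $L^p_\pi$.*

(ii) *$\Lambda$ is contained in a complete interpolating sequence for $L^p_\pi$.*

(iii) *$\Lambda$ is a Carleson sequence, and there is an entire function $G$ of exponential type at most $\pi$, vanishing on $\Lambda$, such that $(|G|/\rho_\Lambda)^p$ satisfies the $(A_p)$ condition on $\mathbb R$.*

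**Theorem 2.** *Let $1<p<\infty$. For a Carleson sequence $\Lambda\subset\mathbb C$ the following are equivalent.*

(i) *$\Lambda$ is sampling for $L^p_\pi$.*

(ii) *There is a meromorphic function $\Phi$ such that $(|\Phi|\rho_\Lambda)^{-p}$ satisfies the $(A_p)$ condition on $\mathbb R$ and*
$$
|\Phi(z)|\rho_\Lambda(z)\le C(1+|z|)e^{-\pi|\Im z|},\qquad z\in\mathbb C\setminus\Lambda. \tag{7}
$$

(iii) *There is a function as in* (ii) *that has a pole at every point of $\Lambda$, and whose zeros are simple and form a Carleson sequence together with $\Lambda$.*

Together with Lemma 1, Theorem 2 describes all sampling sequences. Note that (7) forces the poles of $\Phi$ to be simple and to lie in $\Lambda$. If both $G$ and $\Phi$ exist, then $G\Phi$ is an entire function of polynomial growth with $G\Phi/(1+x^2)\in L^1(\mathbb R)$, hence a constant. In that case $G$ has no zeros outside $\Lambda$, and we are back at the condition of [10] on the generating function.

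## 3. Toeplitz operators that are bounded below

We need the classical invertibility criterion (Rochberg [16]; see also [6, §3]), valid on the circle and on the line. *For unimodular $\psi$, the operator $T_\psi$ is invertible on $H^p$ if and only if $\psi=\bar h/h$, where $h$ is outer and $|h|^p$ satisfies the $(A_p)$ condition.* Here is its one-sided counterpart.

**Theorem 3.** *Let $1<p<\infty$, and let $\phi$ be unimodular on $\mathbb T$ or $\mathbb R$. Then $T_\phi$ is bounded below on $H^p$ if and only if $T_{\phi\bar\Theta}$ is invertible on $H^p$ for some inner function $\Theta$.*

The condition is sufficient because $T_\phi=T_{\phi\bar\Theta}T_\Theta$. For $p=2$, its necessity follows from Nehari's theorem.

We may work on the circle. Indeed, the standard isometry $L^p(\mathbb T)\to L^p(\mathbb R)$ takes $H^p$ to $H^p_+$ and $\overline{H^p_0}$ to $\sigma H^p_-$, where $\sigma=((x-i)/(x+i))^{2/p-1}$. So the passage from the line to the circle just multiplies all symbols by a fixed unimodular function. We therefore assume that
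$$
\|f\|_p\le C\|\phi f+\bar g\|_p,\qquad f\in H^p,\ g\in H^p_0 . \tag{8}
$$
Integrals are taken with respect to normalized Lebesgue measure, and all constants in this section depend only on $p$ and the constant in (8).

Put $\theta=1-2/p$, so that $|\theta|<1$. Let $\mathcal W$ be the set of weights $w=u^\theta$ with $u\ge1$ and $\int u\le5$. It is convex, since $s\mapsto s^{1/\theta}$ is convex for $\theta\ne0$. We first pass from (8) to weighted $L^2$ inequalities, following the ideas of Rubio de Francia [17] and Cotlar and Sadosky [3].

**Lemma 4.** *There is a constant $\kappa<1$ with the following property. If $a,b\ge0$ are bounded and $\|a\|_q,\|b\|_p\le1$, then there are $w\in\mathcal W$ and $F\in H^1$ such that*
$$
|\phi w-F|\le\kappa w,\qquad \int a^2w^{-1}\le5,\qquad\int b^2w\le5 .
$$

*Proof.* Let $u_0=1+a^q+b^p$, and let $\mathcal W_0$ consist of the weights $u^\theta$ with $u\ge u_0$ and $\int u\le5$. This set is convex, and it is closed in $L^1$ by Fatou's lemma. It is either $\{1\}$ or bounded in $L^{1/|\theta|}$, so it is weakly compact in $L^1$. For $w=u^\theta\in\mathcal W_0$ and $Z\ge0$,
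$$
Z^p\le u\ \Rightarrow\ \int Z^2w\le5,\qquad\qquad Z^q\le u\ \Rightarrow\ \int Z^2w^{-1}\le5 . \tag{9}
$$
In particular, the last two inequalities of the lemma hold for all $w\in\mathcal W_0$.

Take finitely many polynomials $f_j,g_j$ with $g_j(0)=0$, not all $f_j$ zero, and put
$$
X=\Big(\sum|\phi f_j+\bar g_j|^2\Big)^{1/2},\qquad Y=\Big(\sum|f_j|^2\Big)^{1/2}.
$$
By (8) and Khintchine's inequality, $\|Y\|_p\le C_0\|X\|_p$. Let $X_1=X/\|X\|_p$, $Y_1=Y/\|Y\|_p$, and $w=(u_0+X_1^p+Y_1^p)^\theta\in\mathcal W_0$. By (9) we have $\int Y_1^2w\le5$ and
$$
1=\Big(\int X_1\cdot X_1^{p-1}\Big)^2\le5\int X_1^2w .
$$
Hence $\int(Y^2-25C_0^2X^2)w\le0$. The bounded functions $Y^2-25C_0^2X^2$ form a convex cone. By the minimax theorem, a single $w\in\mathcal W_0$ satisfies all these inequalities.

Let $E$ be outer with $|E|^2=w$, and put $\psi=\phi\bar E/E$. We have shown that $\|Ef\|_2\le5C_0\|\psi Ef+\overline{Eg}\|_2$ for all polynomials $f,g$ with $g(0)=0$. By Beurling's theorem, $\|f\|_2\le5C_0\|P_+(\psi f)\|_2$ for all $f\in H^2$. So the Hankel operator with symbol $\psi$ has norm at most $\kappa=(1-(5C_0)^{-2})^{1/2}$. Nehari's theorem gives $F_0\in H^\infty$ with $|\psi-F_0|\le\kappa$, and we take $F=F_0E^2$. ∎

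*Proof of Theorem 3.* Call $(w,F)$ a *good pair* if $w\in\mathcal W$, $F\in H^1$ and $|\phi w-F|\le\kappa w$. The good pairs form a convex set. To a good pair we attach the function $v=\arg(\bar\phi F)$, for which $|v|\le\arcsin\kappa$, and an outer function $k$ with
$$
|k|^2=|F|e^{\tilde v},
$$
where $\tilde v$ is the conjugate function. Put $r=\min(p,q)$. We claim that
$$
w|k|^{-2}\in(A_2)\ \text{uniformly},\qquad \|k\|_r+\|1/k\|_r\le C_1,\qquad \phi\bar k\in H^r. \tag{10}
$$
Indeed, the outer function $V=e^{\tilde v-iv}$ satisfies $\Re V^{\pm1}\ge\sqrt{1-\kappa^2}\,|V|^{\pm1}$ and $|V(0)|=1$. So the Poisson integral of $e^{\pm\tilde v}$ is at most $C|V|^{\pm1}$. Since $|k|^2/w\asymp e^{\tilde v}$, this gives the first claim and also $\int(|k|^2/w)^{\pm1}\le C$. The second claim follows by Hölder's inequality, because $w^{\pm1}\le u^{|\theta|}$ and $1/r=(1+|\theta|)/2$. The third holds because $\phi\bar k=FV/k$ belongs to the Smirnov class.

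The function $k$ depends on the data $a,b$ of Lemma 4. To obtain one function that works for all data, we combine a vector-valued inequality with a fixed point argument. (For a related use of fixed points to construct weights, see [18].)

A *test* consists of an arc $J$ and bounded functions $a,b\ge0$ with $\|a\|_q,\|b\|_p\le1$. Its value at $k$ is
$$
\frac1{|J|}\int_J\frac a{|k|}\int_Jb|k| .
$$
We claim that there is a constant $C_2$ such that, for any finite family of tests $(J_j,a_j,b_j)$, $1\le j\le n$, some good pair gives all of them a value at most $C_2$.

Let $\Delta$ be the simplex of probability vectors $c=(c_1,\dots,c_n)$, and put
$$
a_c=\Big(\sum c_ja_j^q\Big)^{1/q},\qquad b_c=\Big(\sum c_jb_j^p\Big)^{1/p}.
$$
For each $c$, Lemma 4 provides a good pair with
$$
\int a_c^2w^{-1}<6,\qquad\int b_c^2w<6, \tag{11}
$$
and the same pair serves in a neighborhood of $c$. The conditions (11) are convex in $w$. A finite partition of unity on $\Delta$ therefore yields good pairs $(w_c,F_c)$ that satisfy (11) and are convex combinations of finitely many fixed pairs, with coefficients continuous in $c$.

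Let $k_c$ be the function attached to $(w_c,F_c)$, and let $\ell_j(c)$ be the value of the $j$-th test at $k_c$. If $c'\to c$, then $F_{c'}\to F_c$ a.e. and $v_{c'}\to v_c$ boundedly a.e. Hence $|k_{c'}|^{\pm1}\to|k_c|^{\pm1}$ in measure, and by (10) also in $L^1$. So the functions $\ell_j$ are continuous.

Let $\mathcal M$ be the Hardy–Littlewood maximal operator. By the theorem of Andersen and John [1], for an $(A_2)$ weight $W$,
$$
\int\Big(\sum(\mathcal Mf_j)^p\Big)^{2/p}W\le C\int\Big(\sum|f_j|^p\Big)^{2/p}W,
$$
with $C$ depending only on $p$ and the $(A_2)$ constant of $W$. We take $f_j=c_j^{1/p}b_j|k_c|$ and $W=w_c|k_c|^{-2}$. Hölder's inequality and (11) then give
$$
\begin{aligned}
\sum c_j\ell_j(c)&\le\int\frac1{|k_c|}\sum c_j^{1/q}a_j\,\mathcal Mf_j\le\int\frac{a_c}{|k_c|}\Big(\sum(\mathcal Mf_j)^p\Big)^{1/p}\\
&\le C\Big(\int a_c^2w_c^{-1}\Big)^{1/2}\Big(\int b_c^2w_c\Big)^{1/2}\le C_2 .
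\end{aligned}
$$
Put $e_j(c)=\max(0,\ell_j(c)-C_2)$. By Brouwer's theorem, the map $c\mapsto(c+e(c))/(1+\sum e_j(c))$ has a fixed point in $\Delta$, at which $c_j\sum_ie_i=e_j$. If $\sum e_i>0$, then $\ell_j(c)>C_2$ whenever $c_j>0$, contrary to the inequality just proved. So all $e_j$ vanish, and the claim follows.

Finally, consider the pairs $(k,h)\in H^r\times H^r$ with $\|k\|_r,\|h\|_r\le C_1$, $kh=1$ in the disk, and $\phi\bar k\in H^r$. They form a weakly compact set. For each test, the condition
$$
\int_Ja|h|\int_Jb|k|\le C_2|J|
$$
defines a weakly closed subset, since both integrals are weakly lower semicontinuous. By the claim, these subsets have the finite intersection property, so some pair belongs to all of them. Taking the supremum over $a$ and $b$, we see that $|h|^p$ satisfies the $(A_p)$ condition. The functions $k$ and $h=1/k$ are outer, and $\Theta=\phi\bar k/k$ is a unimodular function in the Smirnov class, hence inner. Since $\phi\bar\Theta=\bar h/h$, the operator $T_{\phi\bar\Theta}$ is invertible. ∎

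## 4. Approximation of inner functions

A sequence in $\mathbb C^+$ is *separated* if $|z-w|\ge c\,\Im z$ for any two of its members. A Blaschke product is *interpolating* if its zero sequence $\{a_n\}$ is separated and $\sum\Im a_n\,\delta_{a_n}$ is a Carleson measure.

**Theorem 4.** *Let $\Theta$ be an inner function in $\mathbb C^+$, and let $\varepsilon>0$. Then there are an interpolating Blaschke product $B$ and an invertible $g\in H^\infty$ such that*
$$
\|\Theta-Bg\|_\infty<\varepsilon .
$$
*Given a separated sequence $Z\subset\mathbb C^+$, we may arrange that the zeros of $B$ lie outside $Z$ and form a separated sequence together with $Z$.*

For a dyadic interval $J$, put
$$
Q_J=\bar J\times(0,|J|],\qquad W_J=\bar J\times[|J|/2,|J|],\qquad\|F\|_J=\max_{W_J}|F| .
$$
We need two known estimates. The second is a form of a theorem in [4, §VIII.3].

**Lemma 5.** *There is an absolute constant $A>1$ with the following properties.*

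(a) *If the zeros of a finite Blaschke product $b$ satisfy $\sum_{a\in Q_M}\Im a\le L|M|$ for all dyadic $M$, then $\|b\|_J\ge e^{-AL}$ for all dyadic $J$.*

(b) *Let $F\in H^\infty$, $\|F\|_\infty\le1$ and $\|F\|_J\ge\beta$, where $0<\beta<1$. If $K_1,\dots,K_n\subset J$ are disjoint dyadic intervals with $\|F\|_{K_i}\le\beta^A$, then $\sum|K_i|\le|J|/2$.*

*Proof.* (a) Let $c_J$ be the midpoint of $J$. A zero $a$ contributes at most $C|J|\,\Im a/(|J|+|a-c_J|)^2$ to the mean of $\log(1/|b|)$ over $W_J$. The sum of these terms is at most $CL$.

(b) Let $b$ be the Blaschke product whose zeros are the centers $z_i$ of the rectangles $W_{K_i}$. Let $D_i\subset W_{K_i}$ be the closed disk of radius $|K_i|/5$ about $z_i$. As the $K_i$ are disjoint, $\log(1/|b|)\le C$ on every $\partial D_i$. By the maximum principle,
$$
\log\frac1{|F|}\ge\frac AC\,\log\frac1\beta\,\log\frac1{|b|}\qquad\text{outside }\bigcup D_i .
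$$
A point of $W_J$ where $|F|\ge\beta$ lies outside these disks, and there $\log(1/|b|)\ge c\sum|K_i|/|J|$. Hence $\sum|K_i|\le C|J|/(cA)$, and it suffices to take $A$ large. ∎

The main step is the following lemma.

**Lemma 6.** *Let $\Theta\in H^\infty$, $\|\Theta\|_\infty\le1$, and $0<\varepsilon<1$. Then there is $f\in H^\infty$ with $\|f\|_\infty\le1$ and $\inf_J\|\Theta+\varepsilon f\|_J>0$, the infimum being taken over all dyadic intervals.*

*Proof.* Fix $N$, and let $\mathcal D$ be the finite set of dyadic intervals in $[-2^N,2^N)$ of length at least $2^{-N}$. We shall find a finite Blaschke product $b$ such that $\|\Theta+\varepsilon b\|_J\ge c(\varepsilon)>0$ for all $J\in\mathcal D$, with $c(\varepsilon)$ independent of $N$. The lemma then follows from Montel's theorem. The idea is that a suitably placed zero of $b$ prevents cancellation between $\Theta$ and $\varepsilon b$. The difficulty is that the places where zeros are needed depend on $b$ itself.

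*Step 1. A family of Blaschke products.* For $J\in\mathcal D$, choose $a_J\in W_J$ with $|\Theta(a_J)|=\|\Theta\|_J$. Define a path $\gamma_J$ on $[0,1]$ as follows. For $0\le s\le1/2$, put $\gamma_J(s)=c_J+is|J|$. For $1/2\le s\le1$, let $\gamma_J(s)$ move linearly from $c_J+i|J|/2$ to $a_J$. Then $\Im\gamma_J(s)\le2s|J|$.

For $t=\{t_J\}\in[0,1]^{\mathcal D}$, put
$$
b_t(z)=\prod_{J\in\mathcal D}\frac{z-\gamma_J(t_J)}{z-\overline{\gamma_J(t_J)}},\qquad F_t=\frac{\Theta+\varepsilon b_t}2,\qquad L(t)=\max_M\frac1{|M|}\sum_{J\in\mathcal D,\ J\subset M}t_J|J| .
$$
Here $M$ runs over all dyadic intervals, and the maximum is attained in $\mathcal D$. A factor with $t_J=0$ equals $1$. The functions $b_t$ depend continuously on $t$, uniformly on compact subsets of $\mathbb C^+$.

We estimate the sum of $\Im a$ over the zeros $a$ of $b_t$ in a box $Q_M$. The intervals $J$ with $|J|\le2|M|$ that contribute lie in two dyadic intervals of length $2|M|$, so they give at most $8L(t)|M|$. If $|J|\ge4|M|$ and $J$ contributes, then its zero is on the vertical part of $\gamma_J$, and $c_J$ must be an endpoint of $M$. There are at most two such $J$, and they give at most $2|M|$. By Lemma 5(a), $\|b_t\|_J\ge e^{-A(8L(t)+2)}$ for all $J$. Put
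$$
\beta(t)=\frac\varepsilon4\,e^{-A(8L(t)+2)},\qquad\tau(t)=\beta(t)^A<\beta(t).
$$

If $t_J=1$, then $b_t(a_J)=0$, so $\|\Theta\|_J=2|F_t(a_J)|\le2\|F_t\|_J$. It follows that $\varepsilon\|b_t\|_J\le2\|F_t\|_J+\|\Theta\|_J\le4\|F_t\|_J$. Thus
$$
t_J=1\quad\Longrightarrow\quad\|F_t\|_J\ge\beta(t). \tag{12}
$$

*Step 2. The fixed point.* Given $t$, define
$$
d_J=\min\Big(1,\max\Big(0,\,2-\frac{2\|F_t\|_J}{\tau(t)}\Big)\Big).
$$
Thus $d_J>0$ exactly when $\|F_t\|_J<\tau(t)$, and $d_J=1$ exactly when $\|F_t\|_J\le\tau(t)/2$. Let $\hat J$ be the dyadic parent of $J$. Starting from $s_{\hat J}=0$ for the two largest intervals $J\in\mathcal D$, define recursively
$$
s_J=s_{\hat J}+\operatorname{dist}(s_{\hat J},\mathbb Z)+d_J,\qquad t'_J=\min\big(1,\,4(s_J-s_{\hat J})\big). \tag{13}
$$
One may think of $s$ as a clock which is at rest at the integers. Any positive $d_J$ sets it in motion, and it cannot reach the next integer without making a step for which $t'=1$.

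The map $t\mapsto t'$ is a continuous map of the cube $[0,1]^{\mathcal D}$ into itself. By Brouwer's theorem it has a fixed point $t$. We fix this $t$ and drop it from the notation for $F,L,\beta,\tau$.

Call $J$ *full* if $t_J=1$. If $\|F\|_J\le\tau/2$, then $d_J=1$, so $J$ is full by (13), which contradicts (12). Hence
$$
\|F\|_J>\tau/2\qquad\text{for all }J\in\mathcal D .
$$
Since $\tau$ depends only on $\varepsilon$ and $L$, it remains to bound $L$ by an absolute constant.

*Step 3. The bound for $L$.* Let $s(x)=s_K$, where $K$ is the smallest interval of $\mathcal D$ containing $x$, and put
$$
U=\max_{J\in\mathcal D}\frac1{|J|}\int_J\big(s(x)-s_{\hat J}\big)\,dx .
$$
Since $t_K\le4(s_K-s_{\hat K})$, we have $L\le4U$. Fix $J\in\mathcal D$ and $x\in J$, and descend through the intervals of $\mathcal D$ that contain $x$, beginning with $J$. We divide the descent into three stages, any of which may be empty.

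The first stage consists of the intervals before the first full one, $J'$. For each of them, $s_K-s_{\hat K}<1/4$, and hence $\operatorname{dist}(s_{\hat K},\mathbb Z)<1/4$. The values $s_{\hat K}$ therefore stay within $1/4$ of one and the same integer, and the total increase of $s$ is less than $1$.

The second stage begins with $J'$ and stops just before the first interval $K^*\subset J'$ with $d_{K^*}>0$. Here $d=0$, so by (13) $s$ does not exceed $\lceil s_{\hat J'}\rceil$. The total increase is at most $1$.

The third stage is the rest of the descent, beginning with $K^*$. As $x$ varies, the distinct intervals $J'$ are disjoint, and so are the distinct intervals $K^*$. We have $\|F\|_{J'}\ge\beta$ by (12), and $\|F\|_{K^*}<\beta^A$. By Lemma 5(b), the intervals $K^*$ have total length at most $|J|/2$. On each of them the mean increase of $s$ during the third stage is at most $U$.

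Altogether $U\le2+U/2$. Hence $U\le4$ and $L\le16$. ∎

*Proof of Theorem 4.* Let $\varepsilon<1$, take $f$ from Lemma 6, and write $\Theta+\varepsilon f=B_0g_0$ with $B_0$ inner and $g_0$ outer. Then $1-\varepsilon\le|g_0|\le1+\varepsilon$, so $g_0$ is invertible and $\inf_J\|B_0\|_J>0$.

Let $a_n$ be the zeros of $B_0$, $\nu$ its singular measure, and $e^{i\alpha z}$ its exponential factor. For $z\in W_J$,
$$
\log\frac1{|B_0(z)|}\ge c\Big(\alpha|J|+\frac{\nu(J)}{|J|}+\frac1{|J|}\sum_{a_n\in Q_J}\Im a_n\Big).
$$
The right-hand side is therefore bounded uniformly in $J$. Hence $\alpha=0$, $\nu=0$, and $\sum\Im a_n\,\delta_{a_n}$ is a Carleson measure. In particular, $B_0=B_1\cdots B_l$ is a finite product of interpolating Blaschke products.

It remains to separate the zeros. There is $N$ such that each disk $|z-a_n|\le\Im a_n/2$ contains at most $N$ points of $Z$ and $\{a_k\}$, counted with multiplicity. For small $\delta>0$, a comparison of areas lets us choose inductively points $a_n'$ with $|a_n'-a_n|\le\delta\,\Im a_n$, at distance at least $\delta\,\Im a_n/(2\sqrt N)$ from $Z$ and from $a_1',\dots,a_{n-1}'$. The Blaschke product $B=B_1'\cdots B_l'$ with these zeros is interpolating and has the required separation from $Z$.

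By the Schwarz lemma, $|B_j|\le C\delta$ at the zeros of $B_j'$, and vice versa. The interpolation constants of both zero sequences are bounded independently of small $\delta$. By Carleson's interpolation theorem, there are $g_j,g_j'\in H^\infty$ with
$$
\|B_j-B_j'g_j\|_\infty\le C\delta,\qquad\|B_j'-B_jg_j'\|_\infty\le C\delta .
$$
Then $\|g_jg_j'-1\|_\infty\le C\delta$, so $g_j$ is invertible when $\delta$ is small. With $g=g_0g_1\cdots g_l$ we get $\|\Theta-Bg\|_\infty\le\varepsilon+C\delta$. Since $\varepsilon$ and $\delta$ are arbitrarily small, the theorem follows. ∎

## 5. Proof of Theorems 1 and 2: Necessity

Theorems 3 and 4 combine as follows.

**Lemma 7.** *Let $\psi$ be unimodular and uniformly continuous on $\mathbb R$, with $T_\psi$ bounded below on $H^p_+$. Let $\Sigma\subset\mathbb C$ be a Carleson sequence. Then there is a Blaschke product $B$ in $\mathbb C^+$, with simple zeros $\Gamma$, such that $T_{\psi\bar B}$ is invertible on $H^p_+$, $\Gamma$ lies in a half-plane $\Im z\ge y_0>0$ and is disjoint from $\Sigma$, and $\Sigma\cup\Gamma$ is a Carleson sequence.*

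*Proof.* By Theorem 3, $T_{\psi\bar\Theta}$ is invertible for some inner $\Theta$. Apply Theorem 4 with $Z=\Sigma\cap\mathbb C^+$, and with $\varepsilon$ so small that $T_{\psi\overline{Bg}}=T_{\bar g}T_{\psi\bar B}$ is still invertible. Then $T_{\psi\bar B}$ is invertible.

For $\gamma\in\Gamma$, put $e_\gamma(x)=(\Im\gamma)^{1/q}/(x-\bar\gamma)$. This function belongs to $H^p_+$, its norm does not depend on $\gamma$, and $\bar Be_\gamma\in H^p_-$. Hence
$$
c\le\|T_{\psi\bar B}e_\gamma\|_p\le C\|(\psi-\psi(\Re\gamma))e_\gamma\|_p .
$$
By uniform continuity, the right-hand side tends to $0$ with $\Im\gamma$, uniformly in $\Re\gamma$. So $\Im\gamma\ge y_0>0$. It follows from this and Theorem 4 that $\Sigma\cup\Gamma$ satisfies (3) and (4). ∎

For the rest of the proofs, $\phi=\phi_{\Lambda'}$, the products $B_\pm$ are those of $\Lambda'$, and $m$ is the function from Lemma 2. Note that $\rho_{\Lambda'}\asymp1$ on $\mathbb R$.

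*Theorem 1,* (i) ⇒ (ii). Let $\Lambda$ be interpolating. Then it is a Carleson sequence, and $T_\phi$ is onto by Lemmas 2 and 3. So $T_{\bar\phi}$ is bounded below on $H^q_+$. Apply Lemma 7 with exponent $q$, $\psi=\bar\phi$ and $\Sigma=\Lambda\cup\Lambda'$. Taking adjoints, we find that $T_{\phi B}$ is invertible on $H^p_+$. Up to a constant factor, $\phi B=\phi_{\Lambda'\cup\Gamma}$. By Lemma 3, $\Lambda'\cup\Gamma$ is a complete interpolating sequence. By Lemma 2, with $\Gamma$ added to $\Lambda_1$, so is $\Lambda\cup\Gamma$.

*Theorem 1,* (i) ⇒ (iii). With the same $B$, we have $\phi B=\bar h/h$, where $h$ is outer and $|h|^p\in(A_p)$. In particular $h/(z+i)\in H^p_+$. Define
$$
G_1=e^{-i\pi z}B_+Bh\ \text{ in }\mathbb C^+,\qquad G_1=e^{i\pi z}B_-h^\#\ \text{ in }\mathbb C^- .
$$
The boundary values agree on $\mathbb R$ and are attained locally in $L^p$, so $G_1$ is entire by Morera's theorem. We have $|G_1(z)|\le C(1+|z|)|\Im z|^{-1/p}e^{\pi|\Im z|}$, and the mean value property removes the singular factor near $\mathbb R$. Thus $G_1$ has exponential type at most $\pi$, vanishes on $\Lambda'$, and satisfies $|G_1|=|h|$ on $\mathbb R$. The function $G=G_1/m$ is as required.

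*Theorem 2,* (i) ⇒ (iii). Now $T_\phi$ is bounded below on $H^p_+$. Lemma 7, with $\psi=\phi$ and $\Sigma=\Lambda\cup\Lambda'$, gives $\phi=B\bar h/h$, where $h$ is outer and $|h|^p\in(A_p)$. Put $k=1/h$. Then $|k|^q\in(A_q)$, $k/(z+i)\in H^q_+$, and $\phi\bar k=Bk$. Define
$$
\Phi_1=e^{i\pi z}Bk/B_+\ \text{ in }\mathbb C^+,\qquad\Phi_1=e^{-i\pi z}k^\#/B_-\ \text{ in }\mathbb C^- .
$$
Again the boundary values agree, so $\Phi_1$ is meromorphic in $\mathbb C$, with poles exactly at $\Lambda'$. Since $|B_\pm|\asymp\rho_{\Lambda'}$, the argument used for $G_1$ shows that $\Phi_1$ satisfies (7) with $\Lambda'$ in place of $\Lambda$. On $\mathbb R$ we have $|\Phi_1|^{-p}=|h|^p$. This function is locally integrable, so $\Phi_1$ has no real zeros, and its zero sequence is $\Gamma$. The function $\Phi=m\Phi_1$ is as required. ∎

## 6. Proof of Theorems 1 and 2: Sufficiency

The implications (ii) ⇒ (i) in Theorem 1 and (iii) ⇒ (ii) in Theorem 2 are obvious.

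*Theorem 1,* (iii) ⇒ (i). The function $G_1=mG$ is entire of exponential type at most $\pi$, it vanishes on $\Lambda'$, and $|G_1|^p\in(A_p)$. Then $(G_1(z)-G_1(0))/z\in L^p_\pi$, so $e^{\pm i\pi z}G_1$ belongs to the Smirnov class of $\mathbb C^\pm$. Let $h$ be outer with $|h|=|G_1|$ on $\mathbb R$. There are inner functions $\Theta_1,\Theta_2$ in $\mathbb C^+$ such that
$$
G_1=e^{-i\pi z}B_+\Theta_1h\ \text{ in }\mathbb C^+,\qquad G_1=e^{i\pi z}B_-\Theta_2^\#h^\#\ \text{ in }\mathbb C^- .
$$
Comparing boundary values, we get $\phi\,\Theta_1\Theta_2=\bar h/h$. Thus $T_\phi T_{\Theta_1\Theta_2}$ is invertible, and $T_\phi$ is onto. By Lemmas 3 and 2, $\Lambda$ is interpolating.

*Theorem 2,* (ii) ⇒ (i). The function $\Phi_1=\Phi/m$ satisfies (ii) with $\Lambda'$ in place of $\Lambda$. By (7), $e^{\mp i\pi z}B_\pm\Phi_1/(z\pm i)$ is bounded and analytic in $\mathbb C^\pm$. Let $h$ be outer with $|h|=1/|\Phi_1|$ on $\mathbb R$, so that $|h|^p\in(A_p)$. There are inner functions $\Theta_1,\Theta_2$ in $\mathbb C^+$ such that
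$$
\Phi_1=\frac{e^{i\pi z}\Theta_1}{B_+h}\ \text{ in }\mathbb C^+,\qquad\Phi_1=\frac{e^{-i\pi z}\Theta_2^\#}{B_-h^\#}\ \text{ in }\mathbb C^- .
$$
Comparing boundary values, we get $\phi=\Theta_1\Theta_2\,\bar h/h$. Thus $T_\phi=T_{\bar h/h}T_{\Theta_1\Theta_2}$ is bounded below. By Lemmas 3 and 2, $\Lambda$ is sampling. ∎

## 7. Two results on Riesz bases

For $p=2$, the Paley–Wiener theorem turns interpolating sequences into Riesz sequences of normalized exponentials, and complete interpolating sequences into Riesz bases. Theorem 1 therefore gives the following.

**Corollary 1.** *Every Riesz sequence of normalized exponentials $e^{i\lambda t}$, $\lambda\in\mathbb C$, in $L^2(-\pi,\pi)$ is contained in a Riesz basis of normalized exponentials.*

Non-real frequencies are needed in general, even when the given ones are real. This is shown by Seip's example $\{\pm(n+\sqrt n)\}$ in [19, Theorem 2.8]. The analogous assertion for sampling is false, since a sampling sequence need not contain a complete interpolating sequence [19]. Condition (iii) of Theorem 2 takes its place.

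Theorem 4 also settles a question going back to Nikol'skii (see the introduction of [12]).

**Corollary 2.** *For every nonconstant inner function $\Theta$, the model space $K_\Theta=H^2_+\ominus\Theta H^2_+$ has a Riesz basis of normalized reproducing kernels.*

*Proof.* Take $B$ and $g$ from Theorem 4 with $\varepsilon=1/2$. Then $\|\bar\Theta Bg-1\|_\infty<1/2$, so $T_{\bar\Theta B}T_g$ is invertible on $H^2_+$, and hence so is $T_{\bar\Theta B}$. This means that $L^2$ is the direct sum of $BH^2_+$ and $\Theta H^2_-$. Therefore $H^2_+$ is the direct sum of $BH^2_+$ and $K_\Theta=H^2_+\cap\Theta H^2_-$.

Let $a_n$ be the zeros of $B$. By the Shapiro–Shields theorem, $f\mapsto\{(\Im a_n)^{1/2}f(a_n)\}$ is an isomorphism of $K_\Theta$ onto $\ell^2$. Since $|\Theta(a_n)|<1/2$, the reproducing kernel of $K_\Theta$ at $a_n$ has norm comparable to $(\Im a_n)^{-1/2}$. ∎

Two limitations should be noted. Like the criterion of [14], the conditions in Theorems 1 and 2 involve an auxiliary function, and our proofs do not construct it explicitly. Also, we do not prove that $g$ can be taken constant in Theorem 4, so the problem of uniform approximation of inner functions by interpolating Blaschke products is not settled here.
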